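# Transexponential o-minimal structures and a definable Banach–Tarski paradox

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb R_{\rm an,exp}$ remains o-minimal when an analytic Abel function of the exponential is added. Thus an o-minimal expansion of the real field need not be exponentially bounded. More generally, o-minimal functions can grow faster than any prescribed function. We use the new structures to construct an o-minimal field in which a bounded plane region can be doubled by definable area-preserving maps. This answers a question of Hrushovski, Peterzil and Pillay negatively.

## 1. Introduction

### Previous results

**Volumes.** Call two bounded definable subsets of $R^n$, for $R$ an o-minimal field, *isomorphic* if, up to sets of dimension $<n$, a definable $C^1$-diffeomorphism with Jacobian $\pm1$ maps one onto the other. Hrushovski, Peterzil and Pillay [HPP, §5] asked whether every o-minimal field is *amenable for volumes*. That is, for each bounded definable $X$ with nonempty interior, is there a finitely additive, isomorphism-invariant measure $\mu$ with $0<\mu(X)<\infty$?

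The answer is yes for pseudo-real fields [HPP, MS]. Maříková [M] proved that it is yes when $X$ is bounded by an integer and its standard part has interior. Maříková and Shiota [MS] constructed an invariant measure with values in a semiring.

**Growth.** An expansion of the real field is *exponentially bounded* if each definable unary function is eventually bounded by an iterate of $\exp$. Whether every o-minimal expansion has this property is a long-standing question; see [DM2, P, F].

The structure $\mathbb R_{\rm an,exp}$ is exponentially bounded [DM1], as is the Pfaffian closure of any polynomially bounded o-minimal structure [LMS]. Hardy fields can contain transexponential germs [Sj, B]. Padgett [P] proved that the one-variable terms of a transexponential language form a Hardy field. Fu [F] reduced the o-minimality of $\mathbb R_{\rm an,exp}$ with an Abel function to an unproved regularity hypothesis.

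### New results

We settle both questions, using the solution of the second to solve the first.

Put $L_0=\log$. Choose analytic germs $L_1,L_2,\dots$ at $+\infty$, with positive derivatives, such that
$$L_{n+1}(L_n(x))=L_{n+1}(x)-1.$$
Such germs exist [K, BL]: the orbit space of $L_n$ is an analytic circle, and an analytic identification of it with $\mathbb R/\mathbb Z$ lifts to $L_{n+1}$. Put $E_n=L_n^{-1}$. Since $E_1(x+1)=e^{E_1(x)}$, the function $E_1$ outgrows every iterate of $\exp$. We represent each germ on a closed half-line near which it is analytic.

**Theorem A.** *For every such choice, $(\mathbb R_{\rm an,exp},L_1,L_2,\dots)$ is o-minimal.*

**Theorem B.** *For every continuous $g:\mathbb R\to\mathbb R$, some o-minimal expansion of this structure defines an analytic function that eventually exceeds $g$.*

**Theorem C.** *There is an o-minimal expansion $N$ of a real closed field with the following properties.*

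1. *Some nonempty definable open $X\subseteq(0,1)^2$ is, up to finitely many curves, the disjoint union of two sets isomorphic to $X$. Hence $N$ is not amenable for volumes.*
2. *Some continuous definable function on a closed bounded interval has no definable primitive in any o-minimal expansion of any elementary extension of $N$.*

Part 2 shows that Speissegger's Pfaffian closure theorem [Sp] does not extend to arbitrary o-minimal fields.

By theorems of Lion and Wilkie, Theorem A reduces to showing that square systems of equations have no nonstandard nonsingular solutions. At such a solution we exhibit more independent valuations than the equations permit (Proposition 4.2). The count is in the spirit of Ax [A] and Wilkie [W1]. Its new ingredient is that each further derivative of a sufficiently slow function reveals one further iterated logarithm (Lemma 3.2).

## 2. Tools

"Definable" allows parameters. Write $\ell_k$ and $\exp_k$ for the $k$-th iterates of $\log$ and $\exp$.

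Let ${}^*\mathbb R$ be a nonprincipal ultrapower of $\mathbb R$ over $\mathbb N$. It is $\aleph_1$-saturated, and all real functions extend to it. Let $\mathcal O$ be its ring of finite elements and $v$ the associated valuation. Write $x\equiv y$ if $x-y\in\mathcal O$. An *infinite* element always means a positive infinite element.

A *differential family* $\mathcal F$ is a sequence of algebras $\mathcal F_n\subseteq C^\infty(\mathbb R^n)$ containing the real polynomials and closed under partial derivatives and affine substitutions. Write $Z(F)$ for the zero set of $F$.

**Fact 2.1** (Wilkie's theorem of the complement [W2], applied to projections of zero sets). *Let $\mathcal F$ be a differential family. Suppose that for each $F\in\mathcal F_n$, the number of components of $Z(F)\cap H$ is bounded as $H$ ranges over affine subspaces. Then $(\mathbb R,+,\cdot,\mathcal F)$ is o-minimal. Every definable set is obtained from the sets $Z(F)$ by finitely many unions, intersections, coordinate projections and closures.*

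**Fact 2.2** (valuation inequality [W1, D]). *Nonzero elements of ${}^*\mathbb R$ with $\mathbb Q$-linearly independent valuations are independent over $\mathbb R$ for the definable closure of $\mathbb R_{\rm an}$.*

The next lemma is essentially Lion's theorem [L]. We include a proof.

**Lemma 2.3.** *Let $\mathcal F$ be a differential family in which every square system $F\in(\mathcal F_n)^n$ has finitely many nonsingular zeros. Then the hypothesis of Fact 2.1 holds.*

*Proof.* We first show that for $F\in(\mathcal F_{n+k})^n$, the number $\nu(t)$ of nonsingular zeros of $F(\cdot,t)$ is bounded for $t\in\mathbb R^k$. We use induction on $k$, the case $k=0$ being the assumption.

By adding an unknown $y$ and the equation $y\det\partial_xF=1$, we may assume that all zeros are nonsingular. Write $t=(s,\tau)$ with $\tau\in\mathbb R$, and put $z=(x,\tau)$. The set $C_s=\{z:F(z,s)=0\}$ is a smooth curve, closed in $\mathbb R^{n+1}$, on which $\tau$ has no critical point. So $\nu(s,\tau)$ is at most the number of components of $C_s$.

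Each component contains a point nearest to a given point $p$. This gives a solution $(z,\lambda)$ of the square system
$$F(z,s)=0,\qquad z+(\partial_zF)^{T}\lambda=p.$$
For each $s$, Sard's theorem on $C_s\times\mathbb R^n$ shows that all solutions are nonsingular for almost every $p$. By Fubini, one $p$ works for almost every $s$. The induction hypothesis now bounds $\nu(s,\tau)$ uniformly for almost every $s$. Since $\nu$ is lower semicontinuous, the bound holds everywhere.

Now let $F\in\mathcal F_n$ and $G=F^2+|Ax-b|^2$, where $A$ is an $n\times n$ matrix. If $Z(G)$ has at least $m$ components, partition it into $m$ nonempty closed sets $Z_i$. Choose $r$ so that each $Z_i$ meets $\{|x|<r-1\}$. Choose disjoint open neighbourhoods $U_i$ of the compact sets $Z_i\cap\{|x|\le r+1\}$.

For large $\lambda$ and all $|p|<1$, the compact set $\{\lambda G+|x-p|^2\le r^2\}$ lies in $\bigcup U_i$ and meets each $U_i$. So $\lambda G+|x-p|^2$ has at least $m$ local minima. By Sard's theorem they are nondegenerate for almost every $p$. The first part, applied to the gradient with parameters $A,b,\lambda,p$, bounds $m$. ∎

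## 3. Slow functions

Let $h$ be an analytic germ at $+\infty$ with $h'>0$ and $h\to+\infty$. Call $h$

- *moderate* if $h^{(j)}=O(h')$ for all $j\ge1$;
- *gentle* if $h'\to0$ and $h^{(j)}=o(h')$ for all $j\ge2$;
- *slow* if $h\circ\exp_k$ is moderate for all $k\ge0$;
- *very slow* if $h\circ E_n$ is moderate for all $n\ge1$.

If $h$ is gentle, Faà di Bruno's formula gives, for smooth $g$ and $j\ge2$,
$$(g\circ h)^{(j)}=h'\sum_{i=1}^j\varepsilon_{ij}\cdot(g^{(i)}\circ h),\tag{1}$$
where the germs $\varepsilon_{ij}$ tend to $0$ and depend only on $h$. So if $g$ is moderate or gentle, then so is $g\circ h$.

**Lemma 3.1.** *The germs $L_m$, $L_m\circ E_n$ for $m>n$, and $L_m\circ\exp_k$ for $m\ge1$ are gentle. In particular, $L_m$ is slow for $m\ge1$. If $S$ is very slow, then $S\circ E_n$ is slow for all $n\ge1$.*

*Proof.* The germ $\log$ is gentle. Suppose $L_m$ is gentle and put $A=L_{m+1}$, so that $A=A\circ L_m+1$. Let $\mu_j=\max_{1\le i\le j}|A^{(i)}|/A'$. By the chain rule and (1), for large $x$,
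$$A'(x)\le A'(L_mx),\qquad \mu_j(x)\le\mu_j(L_mx).$$
Iterating $L_m$ until we reach a fixed compact interval shows that $A'$ and $\mu_j$ are bounded. The chain rule and (1) then show that $A$ is gentle.

We have $L_{n+1}\circ E_n=L_{n+1}+1$ and $L_1\circ\exp_k=L_1+k$. The assertions about compositions follow by induction from $L_{m+1}\circ u=L_{m+1}\circ(L_m\circ u)+1$. Finally,
$$S\circ E_n\circ\exp_k=(S\circ E_{n+1})\circ(L_{n+1}\circ\exp_k+1)$$
is moderate. ∎

**Lemma 3.2.** *Let $h$ be slow. Then $h=o(\ell_k)$ for all $k$, and $h^{(j)}$ is bounded for all $j\ge1$.*

*Moreover, let $s\ge2$ and let $b\in{}^*\mathbb R$ be infinite. Suppose a subfield $K\supseteq\mathbb R$ of ${}^*\mathbb R$ contains $b$, $\log h'(b)$, and elements $D_1,\dots,D_s$ with*
$$|D_j-h^{(j)}(b)|<b^{-k}\quad\text{for all }k\in\mathbb N.$$
*Then $v(K^\times)$ contains $v(\ell_0b),\dots,v(\ell_sb)$.*

*Proof.* **Step 1: expansions.** Put $\sigma_k=-\log\big((h\circ\exp_k)'\big)$. Its derivatives of positive order are bounded, and
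$$\sigma_k(x)=\log x+\sigma_{k+1}(\log x).$$
Since $\sigma_{k+2}(x)=O(x)$, we get $\sigma_k\sim\log x$. So eventually $x^{-2}\le(h\circ\exp_k)'\le x^{-1/2}$, which gives the first assertions.

Put $\sigma=\sigma_0$ and $a_k=\sigma_k'\circ\ell_k$. Then
$$\sigma=\ell_1+\dots+\ell_k+\sigma_k\circ\ell_k,\qquad a_k=\frac{1+a_{k+1}}{\ell_k}.\tag{2}$$
In particular, $a_k\sim1/\ell_k$.

**Step 2: error terms.** Let $\delta_j=\ell_0\cdots\ell_{j-1}\,\frac d{dx}$ be differentiation with respect to $\ell_j$, so $\delta_{j+1}=\ell_j\delta_j$. Let $B$ be the ring of bounded smooth germs that remain bounded after any finite sequence of the operators $\delta_j$. An element of $B$ with a nonzero limit is a unit.

Each $\delta_j$ sends a bounded Laurent monomial in the $\ell_i$ to a linear combination of bounded monomials. Indeed, the first nonzero exponent is negative, and this remains true in every resulting term. So bounded monomials belong to $B$.

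Consider the ring generated by the bounded monomials, $(\sigma_k\circ\ell_k)/\ell_k$, and the germs $\sigma_k^{(i)}\circ\ell_k$ for $i\ge1$. It consists of bounded germs and is closed under $\delta_0,\dots,\delta_k$. By (2), for all large $k$ it contains any given $a_j$, and also $\ell_2^2(\sigma-\ell_1)/\ell_1$. Hence these germs belong to $B$.

Put $I_j=\ell_j^{-2}B$, an ideal of $B$. Then
$$a_j\in\ell_j^{-1}B,\qquad I_j\subseteq\ell_j^{-1}B\subseteq I_{j+1},\qquad\delta_j(\ell_j^{-1}B)\subseteq I_j.\tag{3}$$

**Step 3: recovering the logarithms.** Define germs $y_j$ by
$$\frac1{y_1}=x\sigma'-1,\qquad\frac1{y_2}=\frac\sigma{y_1}-1,\qquad\frac1{y_{j+1}}=1-\frac{y_{j-1}\,y_j'}{y_{j-1}'}\quad(j\ge2).$$
We claim that they are well defined and satisfy
$$1/y_j\in a_j+I_j.\tag{4}$$
By (2), $1/y_1=a_1$ and $1/y_2=a_2+(\sigma-\ell_1)(1+a_2)/\ell_1$. So (4) holds for $j=1,2$.

If (4) holds for $j$, then $\ell_j/y_j\in1+a_{j+1}+I_{j+1}$ by (2) and (3). Thus $u_j=y_j/\ell_j$ lies in $1-a_{j+1}+I_{j+1}$, and $\delta_{j+1}u_j\in I_{j+1}$. Consequently
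$$\delta_jy_j=u_j+\delta_{j+1}u_j\in1-a_{j+1}+I_{j+1},\qquad
\frac{\delta_{j+1}y_j}{y_j}=1+\frac{\delta_{j+1}u_j}{u_j}\in1+I_{j+1}.$$
The first formula for $j$ and the second for $j-1$ give
$$\frac1{y_{j+1}}=1-\frac{\delta_jy_j}{\delta_jy_{j-1}/y_{j-1}}\in a_{j+1}+I_{j+1}.$$
This proves (4). It also shows that $y_j\sim\ell_j$ and $y_j'\sim\ell_j'$.

**Step 4: stability.** Let $J_s=(x,\sigma,h',\dots,h^{(s)})$. Let $\mathcal R_s$ be the ring of germs $P(J_s)/Q(J_s)$, where $P,Q$ are real polynomials and $|Q(J_s)|$ is eventually bounded below by a power of $x$.

Since $\sigma'=-h''/h'$ and $h'\ge x^{-2}$, differentiation maps $\mathcal R_s$ into $\mathcal R_{s+1}$ for $s\ge1$. Every germ inverted in the definition of the $y_j$ is eventually at least $x^{-2}$. Hence $y_1,y_2\in\mathcal R_2$, and inductively $y_1,\dots,y_s\in\mathcal R_s$.

Evaluate these rational expressions at $(b,-\log h'(b),D_1,\dots,D_s)$. All entries of $J_s$ are $O(x)$, so the results differ infinitesimally from the $y_j(b)$. They are therefore elements of $K$ with valuations $v(\ell_jb)$. ∎

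## 4. The counting inequality

Choose a basis of ${}^*\mathbb R$ over $\mathbb R$ for the definable closure of $\mathbb R_{\rm an}$. Let $\Omega$ be the ${}^*\mathbb R$-vector space freely generated by symbols $d\beta$, for $\beta$ in this basis. Each $a\in{}^*\mathbb R$ equals $g(\beta_1,\dots,\beta_n)$, with $g$ definable in $\mathbb R_{\rm an}$ and distinct basis elements $\beta_i$. Put
$$da=\sum_i\partial_ig(\beta)\,d\beta_i.$$
By $C^1$ cell decomposition, $d$ is well defined and obeys the chain rule for $C^1$ functions definable in $\mathbb R_{\rm an}$. Independent elements have linearly independent differentials. So Fact 2.2 gives the following.

> For a finite-dimensional subspace $V\subseteq\Omega$, the field $K_V=\{a:da\in V\}$ satisfies $\dim_{\mathbb Q}v(K_V^\times)\le\dim V$.

For a real smooth function $g$ and a point $y$ of its extended domain, define the *error form*
$$\langle g,y\rangle=d(g(y))-\sum_i\partial_ig(y)\,dy_i.$$
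It vanishes if $g$ is definable in $\mathbb R_{\rm an}$. It also vanishes if $y$ is finite and $g$ extends analytically to a neighbourhood of the standard part of $y$.

Put $e(z)=e^{-z}d(e^z)-dz$. This map is $\mathbb Q$-linear and vanishes on $\mathcal O$. The forms $\langle\exp,z\rangle$ and $\langle\log,e^z\rangle$ are multiples of $e(z)$.

Evaluating a composition of functions at a point involves finitely many *calls* $(g,y)$, where $g$ is a constituent function and $y$ is its argument.

**Lemma 4.1.** *Let $a$ be a nonsingular zero of a square system $F(\cdot,c)$ of compositions of smooth functions, with $a,c$ tuples in ${}^*\mathbb R$. Suppose $V$ contains the $dc_i$ and the error forms of all calls. Then $K_V$ contains the coordinates of $a$ and the arguments and values of all calls.*

*Proof.* Modulo $V$, the chain rule holds for every call. So $0=d(F(a,c))=\partial_xF(a,c)\,da$ modulo $V$, and hence $da_i\in V$. The rest follows by induction along the composition. ∎

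For infinite $x,y$, write $x\approx_ny$ if $L_n^i(x)\equiv L_n^j(y)$ for some iterates $L_n^i,L_n^j$ with $i,j\ge0$. This is an equivalence relation, because $L_n$ preserves $\equiv$.

**Proposition 4.2.** *Let $X_1,\dots,X_p$ be nonempty finite sets of infinite elements. Assume that $x\equiv y$ within each $X_i$, and that $x\not\approx_0y$ for elements of different $X_i$. Let $h_1,\dots,h_p$ be slow, let $r\ge2$, and let $Z\subseteq{}^*\mathbb R$ be finite. Let $W$ be spanned by the forms*
$$e(z)\ \ (z\in Z),\qquad\langle h_i^{(j)},x\rangle\ \ (x\in X_i,\ 1\le j\le r),\qquad\langle h_i,x\rangle-\langle h_i,y\rangle\ \ (x,y\in X_i).$$
*If $V\supseteq W$ is finite-dimensional and $K_V$ contains $Z$ and all the $X_i$, then $\dim V/W\ge p$.*

*Proof.* Fix $b_i\in X_i$. Adding the same forms to $V$ and $W$ cannot increase $\dim V/W$. Since $h_i'(b_i)\in K_V$, we may therefore add $e(\log h_i'(b_i))$ and assume that $\log h_i'(b_i)\in Z$.

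Put $\Lambda=\mathcal O+\sum_i\sum_{k\ge1}\mathbb Q\,\ell_k(b_i)$. Choose $z_1,\dots,z_m\in Z$ forming a basis of the $\mathbb Q$-span of $Z$ modulo $\Lambda$. Choose $N\ge1$ with
$$Z\subseteq\mathcal O+\sum_l\mathbb Qz_l+\sum_i\sum_{k=1}^N\mathbb Q\,\ell_k(b_i).$$
Add the forms $e(\ell_kb_i)$, for $1\le k\le N$, to $V$ and $W$. Put $s_i=(r+1)|X_i|-1$. Counting generators gives
$$\dim W\le m+pN+\sum_is_i.\tag{5}$$

The field $K=K_V$ contains each $e^{z_l}$, and $\ell_k(b_i)$ for $k\le N$. By induction it also contains $\ell_k(x)$ for $x\in X_i$ and $k\le N$. This is because
$$\ell_k(x)-\ell_k(b_i)=\log\big(\ell_{k-1}(x)/\ell_{k-1}(b_i)\big),$$
and the ratio is infinitesimally close to $1$.

Fix $i$. Put $T=h_i\circ\exp_N$, which is slow, and $\beta=\ell_N(b_i)$. By the chain rule, $K$ contains $T^{(j)}(\xi)$ for $\xi\in\ell_N(X_i)$ and $1\le j\le r$. It contains the differences $T(\xi)-T(\beta)$, by the third type of form in $W$. It also contains
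$$\log T'(\beta)=\log h_i'(b_i)+\ell_1(b_i)+\dots+\ell_N(b_i).$$

List the points of $\ell_N(X_i)$, each repeated $r+1$ times, as $\xi_0,\dots,\xi_{s_i}$. The Hermite divided differences
$$D_j=j!\,T[\xi_0,\dots,\xi_j]\qquad(1\le j\le s_i)$$
are rational in the elements just listed, so they belong to $K$.

By the mean value theorem for divided differences, $D_j=T^{(j)}(\xi)$ for some $\xi$ in the convex hull of the nodes. Here $|\xi-\beta|=O(1/b_i)$ and $b_i\ge e^\beta$. Since $T^{(j+1)}$ is bounded, $D_j-T^{(j)}(\beta)=O(e^{-\beta})$. So Lemma 3.2 applies to $T$ at $\beta$. We conclude that $v(K^\times)$ contains
$$v(e^{z_l})\quad(1\le l\le m),\qquad v(\ell_kb_i)\quad(1\le i\le p,\ 0\le k\le N+s_i).$$

These valuations are $\mathbb Q$-linearly independent. Indeed, a relation among them says that
$$\sum_l q_lz_l+\sum_{i,k} q_{ik}\,\ell_{k+1}(b_i)\in\mathcal O.$$
The choice of the $z_l$ gives $q_l=0$. The infinite elements $\ell_{k+1}(b_i)$ have pairwise distinct valuations, since $\ell_{k+2}(b_i)\equiv\ell_{k'+2}(b_{i'})$ forces $i=i'$ and $k=k'$. So $q_{ik}=0$ as well.

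Hence $\dim V\ge m+\sum_i(N+s_i+1)$. Together with (5), this proves the proposition. ∎

## 5. O-minimality

The following theorem contains Theorem A.

**Theorem 5.1.** *The structure $(\mathbb R_{\rm an,exp},L_1,L_2,\dots)$ is o-minimal, and so is its expansion by any one very slow germ $S$.*

*Proof.* Take the following as basic functions:

- the analytic functions on open sets that are definable in $\mathbb R_{\rm an}$;
- $\exp$ and $\log$;
- all derivatives, of order $\ge0$, of the $L_n$ with $n\ge1$ and of $S$, on the interiors of their half-lines.

Their everywhere defined compositions form a differential family generating the structure. Suppose a square system from this family has infinitely many nonsingular zeros. Then it has a nonsingular zero $a$ in ${}^*\mathbb R$ that is not real. By Lemma 2.3 and Fact 2.1, it suffices to derive a contradiction.

Calls of the third kind at finite arguments have zero error form. Those at infinite arguments will be called *essential*. An identity $h=g\circ u+\text{const}$ lets us rewrite an essential call to a derivative of $h$ by the chain rule. This does not change the system near $a$.

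**Claim.** *After such rewriting, every essential call is to a derivative of a slow function. Moreover, if two essential calls have $\approx_0$-equivalent arguments, then they involve the same slow function and their arguments are $\equiv$-equivalent.*

We use two observations.

(a) If $x\approx_ny$, then $L_{n+1}x\equiv L_{n+1}y$, and so $x\approx_{n+1}y$. This follows from the functional equation.

(b) For $n\ge1$, the iterates $L_n^i(x)$ are pairwise $\approx_{n-1}$-inequivalent. This follows from (a) and $L_n(x)=o(x)$.

Choose $n\ge1$ larger than the index of every $L_m$ that occurs. By (a), we can take $n$ so large that $L_nx\equiv L_ny$ whenever two essential arguments $x,y$ are $\approx_m$-equivalent for some $m$.

Rewrite the essential $S$-calls using $S=(S\circ E_n)\circ L_n$. Declare the resulting calls to derivatives of the slow function $S\circ E_n$ *finished*, and the other essential calls *pending*. We maintain the following conditions as $m$ decreases from $n$ to $1$.

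- The finished calls satisfy the Claim among themselves.
- The pending calls involve only $L_1,\dots,L_m$.
- No finished argument is $\approx_{m-1}$-equivalent to a pending argument.

These conditions hold for $m=n$. If $L_nx\approx_0L_ny$, then $x\approx_ny$, so $L_nx\equiv L_ny$. If $L_nx\approx_{n-1}y$ with $y$ pending, then $L_n^2x\equiv L_ny$ by (a). Then $x\approx_ny$, so $L_n^2x\equiv L_nx$, which is false.

At stage $m$, consider each $\approx_{m-1}$-class containing arguments of pending $L_m$-calls, and let $x_1,\dots,x_t$ be these arguments. Choose $k_i$ so that the elements $L_{m-1}^{k_i}(x_i)$ are all $\equiv$-equivalent. Rewrite the $L_m$-calls at $x_i$ using
$$L_m=L_m\circ L_{m-1}^{k_i}+k_i,$$
and declare the new $L_m$-calls finished. All new arguments stay in the same $\approx_{m-1}$-class, so the finished calls still satisfy the Claim. If $m=1$, no pending calls remain.

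If $m\ge2$, there are new pending calls at $L_{m-1}^k(x_i)$ for $k<k_i$. By (b) and the conditions for $m$, their arguments are $\approx_{m-2}$-inequivalent to all finished arguments. Also by (b), increasing all the $k_i$ by one sufficiently large integer makes the new finished arguments $\approx_{m-2}$-inequivalent to the finitely many old pending arguments. The conditions then hold for $m-1$. This proves the Claim.

Group the essential arguments into $\approx_0$-classes $X_1,\dots,X_p$, with their slow functions $h_1,\dots,h_p$. Let $Z$ consist of the arguments of calls to $\exp$ and the values of calls to $\log$. Let $r\ge2$ bound the orders of the derivatives that occur. Define $W$ as in Proposition 4.2, choose $b_i\in X_i$, and put
$$V=W+\operatorname{span}\{\langle h_i,b_i\rangle:1\le i\le p\}.$$
Then $\dim V/W\le p$, and $V$ contains the error forms of all calls. By Lemma 4.1, $K_V$ contains the coordinates of $a$, the set $Z$, and all the $X_i$.

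There is an infinite $w\in K_V$ that is $\approx_0$-inequivalent to every essential argument. If $p=0$, this holds because $K_V$ properly contains $\mathbb R$. If $p>0$, let $b\in X_i$ be the least essential argument and take $w=h_i(b)$. By Lemma 3.2, $w<\ell_k(b)$ for every $k$, so $w$ is as required.

Put $X_{p+1}=\{w\}$ and $h_{p+1}=L_1$. Add the forms $\langle L_1^{(j)},w\rangle$, for $1\le j\le r$, to both $V$ and $W$. We still have $\dim V/W\le p$, whereas Proposition 4.2 gives $\dim V/W\ge p+1$. ∎

## 6. Arbitrarily fast growth

**Proposition 6.1.** *For every increasing sequence of reals $r_m\to\infty$, there is a very slow $S$ with $S(r_m)\le4m$ for all large $m$.*

Theorem B follows. Take $r_m>\max_{[0,4m+4]}g$. For large $m$ and $u\in[4m,4m+4]$ we get $S^{-1}(u)\ge r_m>g(u)$, and Theorem 5.1 applies.

*Proof.* Put $\Delta_n=(1/L_n')\,\frac d{dx}$, so that $(h\circ E_n)^{(j)}=(\Delta_n^jh)\circ E_n$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $m\ge1$ and parameters satisfying $a_m+2<t_m<b_m-2$, put
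$$q_m(y)=\int_{-\infty}^y\frac{\chi(u-a_m)\chi(b_m-u)}{\cosh(u-t_m)}\,du,\qquad w_m=\frac{L_m'}{\cosh(L_m-t_m)}.$$
Let $Q_m=q_m\circ L_m$, extended by zero to the left. It increases from $0$ to a constant between $1$ and $\pi$. Its two transition intervals are
$$I_m=\{a_m\le L_m\le a_m+1\},\qquad J_m=\{b_m-1\le L_m\le b_m\}.$$
Between them, $Q_m'=w_m$. We choose the parameters in three rounds.

*The $a_m$.* For $i\ge1$ we have $|q_m^{(i)}(y)|\le C_i/\cosh(y-t_m)$, with absolute constants $C_i$. Apply (1) to the gentle germs $L_m\circ E_n$. If $a_m$ is large enough, then for all choices of $t_m$ and $b_m$,
$$|\Delta_n^jQ_m|\le w_m/L_n'\quad\text{on }\{L_m\ge a_m\}\qquad(n<m,\ 2\le j\le m).\tag{6}$$
Choose such $a_m$ so that the $I_m$ are disjoint and move successively to the right, to infinity.

*The $t_m$.* Choose these successively so large that $Q_m(r_m)\le2^{-m}$ for every choice of $b_m$, and that $w_m\le2^{-m}w_{m-1}$ on $I_m$ for $m\ge2$.

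*The $b_m$.* With $y=L_m(x)$, the functional equation gives
$$\frac{w_m(x)}{w_{m+1}(x)}=\frac{\cosh(L_{m+1}(y)+1-t_{m+1})}{L_{m+1}'(y)\cosh(y-t_m)}=e^{-y+o(y)},$$
since $L_{m+1}$ is gentle. So we can choose $b_m$ such that $J_m$ lies to the right of $I_{m+1}$ and $J_{m-1}$, and $w_m\le2^{-m}w_{m+1}$ on $J_m$.

The sum $Q=\sum Q_m$ is locally finite, tends to infinity, and eventually has positive derivative. Also $Q(r_m)\le\pi(m-1)+1$. For $m\ge2$, our choices give
$$w_m\le Q_m'+2^{-m}Q'\quad\text{on }\{a_m\le L_m\le b_m\}.$$
Fix $n$ and $j\ge2$. For large $x$, only indices $m>\max(n,j)$ contribute to $\Delta_n^jQ(x)$. Summing (6) gives $|\Delta_n^jQ|\le2\Delta_nQ$ eventually.

By Whitney's approximation theorem [Wh], for every positive continuous $\varepsilon$ there is an analytic $S$ on $(0,\infty)$ with $|(S-Q)^{(j)}(x)|<\varepsilon(x)$ for $0\le j\le x$. Choose $\varepsilon\le1$ decreasing so fast that $\Delta_n^j(S-Q)=o(\Delta_nQ)$ for each of the countably many pairs $n,j\ge1$. Then $S$ is as required. ∎

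## 7. The flow of the exponential

Extend $L=L_1$ analytically to $\mathbb R$ by $L(e^x)=L(x)+1$. Put $\exp_t(x)=L^{-1}(L(x)+t)$. Let $\Phi(x,t)=\exp_t(x)$ on $(0,\infty)\times(0,2)$, and let $\mathbb R_\Phi=(\mathbb R_{\rm an},\Phi)$. This structure is o-minimal by Theorem A. We have
$$\partial_t\Phi=1/L'(\Phi),\qquad\partial_x\Phi=L'(x)/L'(\Phi).\tag{7}$$
In particular, $\mathbb R_\Phi$ defines $L'$ on $(0,\infty)$. For Theorem C we need the following.

**Proposition 7.1.** *The structure $\mathbb R_\Phi$ is exponentially bounded.*

Let $\mathcal G$ consist of the everywhere defined compositions of analytic functions definable in $\mathbb R_{\rm an}$, the function $\Phi$, and the $L^{(j)}$ on $(0,\infty)$ with $j\ge1$. By (7), $\mathcal G$ is a differential family. It generates $\mathbb R_\Phi$, so by o-minimality it satisfies the hypothesis of Fact 2.1.

Say that two infinite elements have the same *class* if each is bounded by a finite iterate of $\exp$ applied to the other. Classes are convex, and $\approx_0$-equivalent elements have the same class.

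**Lemma 7.2.** *Let $a$ be a nonsingular zero of a square system $F(\cdot,c)$ from $\mathcal G$, with $c\in{}^*\mathbb R^k$. Then the infinite coordinates of $a$ lie in at most $k$ classes.*

*Proof.* Let $X$ consist of the infinite elements among the coordinates of $a$ and the arguments and values of calls. Suppose $X$ meets $q$ classes.

For each $x\in X$ choose an iterated logarithm $\hat x$ of $x$, in such a way that $x\approx_0y$ implies $\hat x\equiv\hat y$. Group the $\hat x$ into $\approx_0$-classes $X_1,\dots,X_p$. Let $Z$ consist of the successive logarithms used. Define $W$ as in Proposition 4.2, with all $h_i=L$ and $r$ large.

By the functional equation and the chain rule, $W$ contains $\langle L^{(j)},x\rangle$ for $1\le j\le r$, and also $\langle L,x\rangle-\langle L,\hat x\rangle$. Adding $p-q$ further forms therefore gives all differences $\langle L,x\rangle-\langle L,y\rangle$ with $x,y\in X$ in the same class. Add the $dc_i$ too, and call the resulting space $V$.

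If $y=\Phi(x,t)$ is infinite, then $x$ and $y$ have the same class. Since $t=L(y)-L(x)$, formula (7) gives
$$L'(y)\,\langle\Phi,(x,t)\rangle=\langle L,x\rangle-\langle L,y\rangle.$$
Thus $V$ contains the error forms of all calls. By Lemma 4.1, $K_V$ contains $X$, and hence also $Z$ and the $X_i$. Proposition 4.2 gives $p\le\dim V/W\le p-q+k$. ∎

Call $Y\subseteq{}^*\mathbb R^n$ *existential* if $Y=\{y:\exists z\ G(c,y,z)=0\}$, with $G\in\mathcal G$ and $c$ a tuple in ${}^*\mathbb R$. Let $\operatorname{st}Y\subseteq\mathbb R^n$ be the set of standard parts of its finite points. This set is closed.

**Lemma 7.3.** *Every closed set definable in $\mathbb R_\Phi$ equals $\operatorname{st}Y$ for some existential $Y$.*

*Proof.* The sets $\operatorname{st}Y$ include the zero sets from $\mathcal G$. They are closed under finite unions, products and permutations of coordinates.

For intersections we use the argument of [M, Lemma 2.2]. For each point of a countable dense subset of $\operatorname{st}Y\cap\operatorname{st}Y'$, choose a lift in $Y$ and a lift in $Y'$. By saturation, some infinitesimal $\varepsilon$ exceeds all distances between corresponding lifts. Then
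$$\operatorname{st}Y\cap\operatorname{st}Y'=\operatorname{st}\{y\in Y:\exists y'\in Y'\ |y-y'|<\varepsilon\}.$$

Next, let $A$ be the closure of a coordinate projection $\pi(\operatorname{st}Y)$. If a closed rational box $Q$ misses $A$, then ${}^*Q$ misses $\pi(Y\cap\{|y|<\rho\})$ for every finite $\rho$. By saturation, one infinite $\rho$ has this property for all such $Q$. Then $A=\operatorname{st}\pi(Y\cap\{|y|<\rho\})$.

So the projections of the sets $\operatorname{st}Y$ are closed under the four operations of Fact 2.1, and they include every definable set. The preceding paragraph now gives the assertion for closed sets. ∎

*Proof of Proposition 7.1.* Suppose it fails. Inverting a transexponential definable function gives a definable, continuous, increasing, unbounded $h$ on some $[x_0,\infty)$, with $0<h(x)<x$ and $h=o(\ell_k)$ for all $k$.

By Lemma 7.3, the graph of $h$ is the standard part of a member of a family
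$$Y_c=\{(x,y):\exists z\ G(c,x,y,z)=0\}.$$
We may assume that $G\ge0$ and that every $Y_c$ lies in $\{0\le y\le x\}$. By transfer, for each real $R>x_0$ there is a real tuple $c$ with these two properties.

- Each $\xi\in[x_0,R]$ is at distance $<1$ from the first coordinate of a point of $Y_c$.
- Each point of $Y_c$ with $x\le R+3$ is within distance $1$ of the graph of $h$.

For $w=(x,y,z)$, $\xi\in[x_0,R]$ and $|p|\le1$, put
$$P_\xi(w)=\lambda G(c,w)+(x-\xi)^2+\eta|w-p|^2.$$
By compactness, finitely many zeros of $G(c,\cdot)$ witness the first property. So for small $\eta>0$, we have $\min P_\xi<2$ for all $\xi$, $p$ and $\lambda>0$. All minimizers then lie in a fixed ball and satisfy $G<2/\lambda$ and $|x-\xi|<2$. For large $\lambda$, they are within distance $1$ of a zero of $G(c,\cdot)$. By the second property, for $\xi\ge x_0+4$ every minimizer satisfies
$$h(\xi-4)-2\le y\le h(\xi+4)+2.\tag{8}$$
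By Sard and Fubini, we can choose $p$ so that the set of $\xi$ for which $P_\xi$ has a degenerate critical point has empty interior.

Transfer these choices to an infinite $R$. The exceptional set of $\xi$ is definable and has empty interior, so it is finite by o-minimality. Put $\xi_0=R$. Recursively, let $w_i=(x_i',y_i,z_i)$ minimize $P_{\xi_i}$, and put $\xi_{i+1}=y_i$. By (8), the $\xi_i$ are infinite and their classes strictly decrease. Choose $j$ so that no $\xi_i$ with $i\ge j$ is exceptional.

For every $m$, the tuple $(w_j,\dots,w_{j+m})$ is a nonsingular zero of the block triangular system
$$\nabla P_{\xi_j}(w_j)=0,\qquad\nabla P_{y_i}(w_{i+1})=0\quad(j\le i<j+m).$$
Its only parameters are $c,\lambda,\eta,p,\xi_j$, but its coordinates meet at least $m+1$ classes. For large $m$, this contradicts Lemma 7.2. ∎

## 8. Proof of Theorem C

Let $T$ be the theory of $\mathbb R_\Phi$ with constants for all reals. Write $K\langle A\rangle$ for definable closure in $T$; it is an elementary submodel.

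In any model of $T$, composing $\Phi$ with iterates of $\exp$ and $\log$ defines $\exp_t(x)$ for infinite $x$ and finite $t$. This is an action of the additive group of finite elements. The map $t\mapsto\exp_t(x)$ is an increasing bijection onto the class of $x$.

### Classes in models of $T$

**Lemma 8.1.** *(i) A model $\mathbb R\langle a_1,\dots,a_k\rangle$ has at most $k$ classes. (ii) For $K\models T$, an extension $K\langle x\rangle$ has at most one class that misses $K$.*

*Proof.* (i) It suffices to show that if $x_1<\dots<x_m$ have distinct classes, then $x_i>\mathbb R\langle x_1,\dots,x_{i-1}\rangle$ for each $i$. Such elements are then independent.

This is clear for $m=1$. Assume it for $m$. All such $m$-tuples $x$ then have the same type over $\mathbb R$, of dimension $m$. A given $\mathbb R$-definable function $g$ is continuous on an $\mathbb R$-definable open cell $U$ containing $x$. Every point within distance $1$ of $x$ has the same type as $x$, so it lies in $U$. The definable function
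$$r\mapsto\max\{|g(y)|:|y|\le r,\ \operatorname{dist}(y,U^c)\ge1\}$$
is eventually bounded by some $\exp_l$, by Proposition 7.1. So $|g(x)|\le\exp_l(|x|)$, which is below every higher class. This proves the statement for $m+1$.

(ii) Otherwise, by exchange, there are $y$ and a $K$-definable function $g$ such that $y$ and $g(y)$ have distinct classes, both missing $K$. Suppose $g$ uses $k$ parameters.

Choose realizations $y_1,y_2,\dots$ of $\operatorname{tp}(y/K)$ such that the type of $y_{i+1}$ over $K_i=K\langle y_1,\dots,y_i\rangle$ is finitely satisfiable in $K$. The classes of $y_{i+1}$ and $g(y_{i+1})$ miss $K_i$. Indeed, if either element lay in $[\ell_l(b),\exp_l(b)]$ with $b\in K_i$ infinite, finite satisfiability would put an element of $K$ in its class.

We obtain a model with $k+m$ generators and at least $2m$ classes. For $m>k$, this contradicts (i). ∎

### The structure

By compactness, choose infinite elements $x_\theta$, for real $\theta\in[0,1]$, in strictly increasing classes. Put $M=\mathbb R\langle x_\theta:\theta\in[0,1]\rangle$. By Lemma 8.1(i), $M$ has no other classes. So each infinite element of $M$ is uniquely of the form $\exp_t(x_\theta)$ with $t$ finite.

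Fix an irrational $\alpha\in(0,1)$. Put $a=x_0$, $b=x_1$, $c=x_{1-\alpha}$ and $c'=x_\alpha$. Define increasing bijections $\varphi_1:[a,c]\to[c',b]$ and $\varphi_2:[c,b]\to[a,c']$ by
$$\varphi_1(\exp_tx_\theta)=\exp_{2t}x_{\theta+\alpha},\qquad\varphi_2(\exp_tx_\theta)=\exp_{2t}x_{\theta+\alpha-1}.$$
Let $N=(M,\varphi_1,\varphi_2)$. Let $\varphi$ be the bijection of $[a,b)$ given by $\varphi_1$ on $[a,c)$ and by $\varphi_2$ on $[c,b)$. It rotates the classes, and it doubles the flow parameter within each class.

The following properties hold in $N$. They are expressed by first-order schemes, so they also hold in its elementary extensions.

**(P1)** If $t$ is finite and $x,\exp_tx\in\operatorname{dom}\varphi_i$, then $\varphi_i(\exp_tx)=\exp_{2t}\varphi_i(x)$. The same holds for $\varphi_i^{-1}$, with $t/2$ in place of $2t$.

**(P2)** For each $n\ge1$, a fixed finite subset of $M$ contains a point strictly between $x$ and $\varphi^n(x)$, for every $x\in[a,b)$.

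For (P2), take $\{x_{j/J}:0\le j\le J\}$ with $1/J<\operatorname{dist}(n\alpha,\mathbb Z)$.

**Proposition 8.2.** *The structure $N$ is o-minimal.*

*Proof.* Work in a sufficiently saturated elementary extension of $N$. Call a small $T$-elementary submodel $K\supseteq M$ *closed* if it is closed under the four maps $\varphi_i^{\pm1}$.

Let $\tau:K\to K'$ be a $T$-isomorphism over $M$ between closed submodels, commuting with these maps. Let $x\notin K$, and let $x'$ realize the image under $\tau$ of the cut of $x$ over $K$. We show that $\tau$ extends to another such isomorphism sending $x$ to $x'$. By o-minimality of $T$, it first extends to a $T$-isomorphism $K\langle x\rangle\to K'\langle x'\rangle$.

Let $\psi$ be one of the four maps, and consider a $T$-elementary extension of $\tau$ to a model $K_1$. Say that it *respects $\psi$ at* $u\in K_1\cap\operatorname{dom}\psi$ if $\psi(u)\in K_1$ and $\tau\psi(u)=\psi\tau(u)$. By (P1), it then respects $\psi$ at every point of $K_1\cap\operatorname{dom}\psi$ in the class of $u$.

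A class meeting both $K$ and $\operatorname{dom}\psi$ meets their intersection, because classes are convex and the endpoints of $\operatorname{dom}\psi$ lie in $K$. So $\psi$ is automatically respected on all classes meeting $K$. If every class in $K\langle x\rangle\cap[a,b]$ meets $K$, we are done.

Otherwise, choose $y\in K\langle x\rangle\cap[a,b]$ whose class misses $K$. Then $K\langle x\rangle=K\langle y\rangle$. For $n\in\mathbb Z$, put $y_n=\varphi^n(y)$ and $y_n'=\varphi^n(\tau y)$. We have the following.

- By (P1), the classes of the $y_n$ miss $K$, and those of the $y_n'$ miss $K'$.
- By monotonicity of the $\varphi_i$, the element $y_n'$ realizes the image of the cut of $y_n$ over $K$.
- By (P2), these cuts are pairwise distinct. So the $y_n$ have distinct classes, and their order is determined by their cuts over $K$.

Suppose $\tau$ has been extended to $K_1=K\langle y_n:n\in A\rangle$, with $y_n\mapsto y_n'$, where $A$ is finite and contains $0$. By repeated use of Lemma 8.1(ii), every class of $K_1$ meets $K$ or contains some $y_n$ with $n\in A$. For $m\notin A$, the cut of $y_m$ over $K_1$ is therefore determined by its cut over $K$. The same holds on the primed side. So we can extend $\tau$ by $y_m\mapsto y_m'$.

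Continuing, we extend $\tau$ to $K\langle y_n:n\in\mathbb Z\rangle$. Every class of this model meets $K$ or contains some $y_n$. Hence all four maps are respected everywhere, and the domain and image are closed.

These isomorphisms thus form a back-and-forth system, so they are elementary in the language of $N$. Taking $\tau=\mathrm{id}_M$ shows that the type of an element over $M$ is determined by its cut. By compactness, every definable subset of $N$ is a finite union of points and intervals. ∎

### The paradox

Let $f$ be the interpretation of $L'$ on $[a,b]$. It is definable, smooth, positive and infinitesimal, and $\partial_t\exp_t(x)|_{t=0}=1/f(x)$. By (P1), each $\varphi_i$ is smooth on the interior of its domain. Differentiating (P1) at $t=0$ gives
$$f(\varphi(x))\,\varphi'(x)=2f(x)\qquad(a<x<b,\ x\ne c).\tag{9}$$

Let $X=\{(x,y):a<x<b,\ 0<y<f(x)\}$. On $X\setminus\{x=c\}$ define
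$$\Psi_0(x,y)=\Big(\varphi(x),\frac{y}{\varphi'(x)}\Big),\qquad\Psi_1(x,y)=\Big(\varphi(x),\frac{y+f(x)}{\varphi'(x)}\Big).$$
Both are definable $C^1$-diffeomorphisms onto their images, with Jacobian $1$. By (9), their images are the parts of $X\setminus\{x=c'\}$ below and above the graph of $f/2$.

Sets of dimension $<2$ are isomorphic to the empty set. So every finitely additive invariant measure satisfies $\mu(X)=2\mu(X)$, and hence $\mu(X)\in\{0,\infty\}$. Conjugating by $(x,y)\mapsto(x/b,y)$ places $X$ in $(0,1)^2$ and preserves the Jacobians. This proves part 1 of Theorem C. The decomposition persists in all elementary extensions, including the saturated ones considered in [M].

For part 2, suppose that a primitive $F$ of $f$ on $[a,b]$ is definable in an o-minimal expansion of an elementary extension of $N$. By (9) and the mean value theorem, each $F\circ\varphi_i-2F$ is constant. Hence
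$$F(b)-F(c')=2\big(F(c)-F(a)\big),\qquad F(c')-F(a)=2\big(F(b)-F(c)\big).$$
Adding these equations gives $F(b)=F(a)$, which contradicts $f>0$. ∎
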